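\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exe}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pol}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\id}{\mathrm{id}}
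\newcommand{\cou}{\varepsilon}
\DeclareMathOperator{\rep}{Rep}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\mor}{Mor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}

\title{Yetter-Drinfeld actions and a normal subgroup theorem for quantum groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for ergodic braided commutative Yetter-Drinfeld algebras over the $q$-deformation of a compact simple Lie group of rank at least two. In categorical terms, a unitary tensor functor on its representation category is fully faithful, or factors through a proper Levi subgroup, or preserves dimensions and generates a fusion category. This is a counterpart of theorems of G. Margulis and of A. Nevo and R. Zimmer. We then deduce that when $q$ is not an algebraic unit, every unitary fiber functor comes from a Levi subgroup whose simple factors have rank one. Finally, we show that a quantum group of Kac type which is monoidally equivalent to such a deformation has only finite proper quantum subgroups.
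\end{abstract}

\maketitle

\section{Introduction}

The homogeneous spaces of a compact quantum group $\G$ are its ergodic actions. Their spectral theory was developed by F. Boca in \cite{Bo95}, and C. Pinzari and J. E. Roberts showed in \cite{PR08} that they can be recovered from functors on the representation category $\rep(\G)$. Those which carry a braided commutative Yetter-Drinfeld structure are the closest to quotients by subgroups: by a theorem of S. Neshveyev and M. Yamashita \cite{NY14}, they correspond to unitary tensor functors defined on $\rep(\G)$. They therefore account for the quantum subgroups of $\G$, for the quantum groups which are monoidally equivalent to $\G$ in the sense of \cite{BDV06}, and for the quantum subgroups of the latter. In \cite{FTW23}, A. Freslon, F. Taipe and S. Wang characterized these structures in terms of spectral functors, proved that they are preserved by induction from a quantum subgroup, and studied their existence for actions of easy quantum groups. It is natural to ask for a description of all of them.

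In rank one there are far too many. Ergodic actions of $SU_{q}(2)$ were classified in terms of weighted graphs by K. De Commer and M. Yamashita \cite{DCY15}, but every extremal subfactor of index greater than $4$ yields a unitary tensor functor on some $\rep(SO_{q}(3))$. For the deformation $K_{q}$ of a compact Lie group of higher rank, much less is known. R. Tomatsu identified in \cite{To07} the Poisson boundary of its dual with the quantum flag manifold. Neshveyev and Yamashita used this in \cite{NY16, NY17} to show that a fiber functor which gives the \emph{classical} dimensions factors through the maximal torus. As far as we know, there is no general result without such an amenability assumption, even for fiber functors on $\rep(SU_{q}(3))$. On the other hand, Y. Arano proved in \cite{Ar17} that $\rep(K_{q})$ has property (T) in higher rank, which suggests comparing it with a lattice in a semisimple Lie group.

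The purpose of this work is to show that the comparison extends to the normal subgroup theorem. Let $K$ be simple of rank at least two, let $0 < q < 1$, and let $F$ be a unitary tensor functor from $\rep(K_{q})$ to a C*-tensor category with simple unit. We prove in Theorem \ref{thm:main} that exactly one of the following holds: $F$ is fully faithful; $F$ factors through the restriction to a proper Levi subgroup; or $F$ preserves dimensions and its image generates a fusion category. In other words, a non-trivial ergodic braided commutative Yetter-Drinfeld algebra is either induced, in the sense of \cite{FTW23}, from a proper Levi subgroup, or is the analogue of a quotient by a lattice.

The last case can only occur when $q$ is an algebraic unit. For all other values of $q$, we obtain that every unitary fiber functor on $\rep(K_{q})$ comes from a Levi subgroup whose simple factors have rank one. For $SU_{q}(3)$, this reduces the description of all monoidally equivalent quantum groups to the known case of $U_{q}(2)$. In the other direction, if a compact quantum group of Kac type is monoidally equivalent to $K_{q}$, then all its proper closed quantum subgroups are finite. This applies to the quantum automorphism group of the Higman-Sims graph.

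Our strategy comes from the ergodic theory of semisimple groups. Contracting along a wall of the Weyl chamber, and combining amenability with property (T), are ideas of G. Margulis \cite{Ma91}. The two halves of our theorem correspond to the results of A. Nevo and R. Zimmer \cite{NZ99, NZ02} and of G. Stuck and R. Zimmer \cite{SZ94}, and a version of the former for actions of Lie groups on von Neumann algebras is due to R. Boutonnet and C. Houdayer \cite{BH21}. There are two obstacles to following them. The first is that the quantum complexification of $K$ contains no split torus with which to contract. We use instead the completely positive maps given by the coefficients of highest weight vectors. The second is that there are no points, hence no stabilizers, while \cite{NZ02} relies on the map sending a point to the Lie algebra of its stabilizer. We replace this by a second contraction along an adjacent wall.

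The paper is organized as follows. Section \ref{sec:prelim} fixes notations and states the results that we use. In Section \ref{sec:contraction} we develop the contraction procedure for an arbitrary braided commutative Yetter-Drinfeld algebra. The structure theorem is stated and proved in Section \ref{sec:structure}, in two parts according to whether or not there is an invariant state, and Section \ref{sec:applications} contains the applications. An appendix recalls the proof of a known fact about Levi subgroups.

\subsection*{Conventions} Inner products are linear in the first variable and all algebras are unital. C*-tensor categories are closed under finite direct sums and subobjects, but their unit is not assumed to be simple. A number $0 < q < 1$ is fixed throughout.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{NT13} for compact quantum groups and C*-tensor categories.

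\subsection{Deformations of compact Lie groups}

Let $K$ be a compact connected Lie group with maximal torus $\T$, set of simple roots $\Pi$ and half-sum of positive roots $\varrho$. We fix an invariant inner product such that $(\gamma, \gamma)\in 2\Z$ for every root $\gamma$. We denote by $\G = K_{q}$ the corresponding Drinfeld-Jimbo deformation, by $\pol = \pol(\G)$ its Hopf $*$-algebra and by $h$ its Haar state. The quantum group $\G$ is coamenable \cite[Sec 2.7]{NT13}, so that there is no need to distinguish between reduced and universal completions, and its dual $\widehat{\G}$ has invariant means \cite{To06}.

Matrix coefficients are always taken in orthonormal bases of weight vectors. For a dominant weight $\lambda$, let $u^{\lambda}$ be the irreducible representation with highest weight $\lambda$. The highest weight vector and its index are both denoted by $\xi$. Replacing $\Pi$ by $-\Pi$ if necessary, the orthogonality relations give
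\begin{equation}\label{eq:orth}
h\big((u^{\lambda}_{i\xi})^{*}u^{\lambda}_{j\xi}\big) = \delta_{ij}\,p_{\lambda}(j), \qquad p_{\lambda}(j) = \frac{q^{-2(\varrho, \wt j)}}{\dim_{q}u^{\lambda}}.
\end{equation}
We set $a_{\lambda} = u^{\lambda}_{\xi\xi}$, so that $a_{\lambda}a_{\mu} = a_{\lambda+\mu}$. For any representation $v$, the $R$-matrix provides an invertible intertwiner $c\in \mor(u^{\lambda}\boxtimes v, v\boxtimes u^{\lambda})$ such that for every weight vector $\eta$ of $v$,
\begin{equation}\label{eq:braiding}
c(\xi\otimes\eta) = q^{\pm(\lambda, \wt\eta)}\,\eta\otimes\xi,
\end{equation}
the sign depending only on conventions.

To a subset $I\subset\Pi$ corresponds a \emph{Levi subgroup} $\LL_{I}\subset\G$, which is the deformation of the subgroup of $K$ containing $\T$ with simple roots $I$. We write $\pi_{I} : \pol\to\pol(\LL_{I})$ for the quotient map and $h_{I}$ for the Haar state of $\LL_{I}$ composed with $\pi_{I}$. Thus $\LL_{\emptyset} = \T$, and we abbreviate $\LL_{\{\gamma\}}$, $\pi_{\{\gamma\}}$, $h_{\{\gamma\}}$ into $\LL_{\gamma}$, $\pi_{\gamma}$, $h_{\gamma}$. The Levi subgroups are the only closed quantum subgroups of $\G$ containing $\T$, see Appendix \ref{app:levi}.

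\subsection{Yetter-Drinfeld algebras}

We follow the conventions of \cite{FTW23}. Let $\alpha : A\to A\otimes C(\G)$ be an action on a C*-algebra, with algebraic core $\cA$, and write $\alpha(b) = b_{[0]}\otimes b_{[1]}$ for $b\in\cA$. If the action is ergodic, then its spectral subspaces are finite-dimensional, and it has a unique invariant state, which is faithful \cite{Bo95}.

\begin{defi}
A \emph{Yetter-Drinfeld structure} on $A$ is a right action $\lhd$ of $\pol$ on $\cA$ such that $\beta_{u}(b) = \sum e_{ij}\otimes(b\lhd u_{ij})$ is a unital $*$-homomorphism for each unitary representation $u$, and
\begin{equation}\tag{YD}\label{eq:yd}
\alpha(b\lhd a) = (b_{[0]}\lhd a_{(2)})\otimes S(a_{(1)})b_{[1]}a_{(3)}.
\end{equation}
It is \emph{braided commutative} if moreover
\begin{equation}\tag{BC}\label{eq:bc}
bc = c_{[0]}(b\lhd c_{[1]}) \quad\text{for all } b, c\in\cA.
\end{equation}
\end{defi}

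The maps $\beta_{u}$ extend to $A$, and we have $(b\lhd a)^{*} = b^{*}\lhd S(a)^{*}$. Evaluating \eqref{eq:yd} at $t\in\T$ gives
\begin{equation}\label{eq:weights}
t\cdot(b\lhd u_{ij}) = t^{\wt j - \wt i}\,(t\cdot b)\lhd u_{ij}.
\end{equation}
The basic example is $\pol$ itself, with the coproduct and $f\lhd a = S(a_{(1)})fa_{(2)}$. It contains the subalgebras $\pol(\HH\backslash\G)$ for the closed quantum subgroups $\HH$.

A braided commutative Yetter-Drinfeld algebra $A$ defines a C*-tensor category $\cC_{A}$. It is the completion under subobjects of the category whose objects are those of $\rep(\G)$ and whose morphisms are
\[
\cC_{A}(u, v) = \{X\in\B(H_{u}, H_{v})\otimes A \mid (\id\otimes\alpha)(X) = v_{13}^{*}X_{12}u_{13}\}.
\]
Tensor products with identity morphisms are given by $1_{w}\otimes X = \id_{H_{w}}\otimes X$ and $X\otimes 1_{w} = (\id\otimes\beta_{w})(X)$. There is an obvious unitary tensor functor $F_{A} : \rep(\G)\to\cC_{A}$. We say that a functor $F$ is \emph{dominant} if every object of its target is a subobject of some $F(u)$. The following is \cite[Thm 2.1 and Thm 3.1]{NY14}.

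\begin{theo}\label{thm:duality}
\begin{enumerate}
\item The assignment $A\mapsto(\cC_{A}, F_{A})$ is an equivalence between the category of braided commutative Yetter-Drinfeld C*-algebras and the category of dominant unitary tensor functors on $\rep(\G)$.
\item Any Yetter-Drinfeld $*$-subalgebra of $\pol$ is of the form $\pol(\HH\backslash\G)$ for a closed quantum subgroup $\HH$. The corresponding functor is the restriction to $\HH$.
\end{enumerate}
\end{theo}

The unit of $\cC_{A}$ is simple if and only if $A$ is ergodic, and $F_{A}$ is fully faithful if and only if $A = \C$. Note also that a Yetter-Drinfeld $*$-subalgebra of $\pol(\T\backslash\G)$ is of the form $\pol(\LL_{I}\backslash\G)$.

\begin{defi}
A state $\psi$ on $A$ is \emph{$\widehat{\G}$-invariant} if $\psi(b\lhd a) = \cou(a)\psi(b)$ for all $b\in\cA$ and $a\in\pol$. It is \emph{parabolic} if it is both $\widehat{\G}$-invariant and $\T$-invariant.
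\end{defi}

\begin{lem}\label{lem:states}
Let $A$ be a braided commutative Yetter-Drinfeld algebra.
\begin{enumerate}
\item A parabolic state on a Yetter-Drinfeld subalgebra of $A$ extends to a parabolic state on $A$. In particular, parabolic states exist.
\item Let $\psi$ be $\G$-invariant and $\widehat{\G}$-invariant, and let $(R, \bar{R})$ be a standard solution of the conjugate equations for $u\in\rep(\G)$. Then, for all $X\in\cC_{A}(u, u)$,
\[
\psi(R^{*}(1\otimes X)R) = \psi(\bar{R}^{*}(X\otimes 1)\bar{R}).
\]
If moreover $A$ is ergodic, then $F_{A}$ preserves intrinsic dimensions.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\psi_{0}$ be any extension. Applying an invariant mean to $((\id\otimes\psi_{0})\beta_{u^{\lambda}}(b))_{\lambda}\in\ell^{\infty}(\widehat{\G})$ yields a $\widehat{\G}$-invariant extension. By \eqref{eq:weights}, its average over $\T$ is still $\widehat{\G}$-invariant.

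(2) By $\G$-invariance, $\id\otimes\psi$ maps $\cC_{A}(u, v)$ to $\mor(u, v)$. It is a bimodule map over the intertwiners and, by $\widehat{\G}$-invariance, it commutes with tensoring by identities on both sides. Both members are therefore equal to the categorical trace of $(\id\otimes\psi)(X)$. In the ergodic case, this says that $(R, \bar{R})$ is standard in $\cC_{A}$, see \cite[Sec 2.2]{NT13}.
\end{proof}

\subsection{Property (T)}

Let $\cD$ be a rigid C*-tensor category with simple unit and intrinsic dimension $d$. For an object $U$, let $N_{U}(Y, Y')$ be the multiplicity of $Y'$ in $Y\otimes U$. This matrix defines an operator $N_{U}$ on $\ell^{2}(\irr(\cD))$ of norm at most $d(U)$.

If $K$ is simple of rank at least two, then $\rep(\G)$ has property (T) in the sense of \cite{PV15}: an admissible representation of its fusion algebra with almost invariant vectors has a non-zero invariant vector. This is Arano's theorem \cite{Ar17}; see \cite[Sec 5 and 6]{PV15} for the categorical formulation and for the passage to subcategories of finite index, which covers the groups which are not simply connected. We will use it in the following form.

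\begin{propo}\label{prop:T}
Let $K$ be simple of rank at least two and let $F : \rep(\G)\to\cD$ be a dominant unitary tensor functor preserving dimensions. Assume that there is a net of unit vectors $\zeta_{i}\in\ell^{2}(\irr(\cD))$ such that $\langle N_{F(u)}\zeta_{i}, \zeta_{i}\rangle\to\dim_{q}u$ for all $u$. Then $\irr(\cD)$ is finite.
\end{propo}

\begin{proof}
Admissible representations are the weight zero parts of representations of the annular algebra \cite{GJ16}. Since $F$ sends standard solutions to standard solutions, it induces a $*$-homomorphism of annular algebras. The regular representation of $\cD$, which is given by the operators $N_{U}$ up to the symmetry $Y\mapsto\bar{Y}$, is therefore admissible for $\rep(\G)$. By property (T), there is $\zeta\neq 0$ such that $N_{U}\zeta = d(U)\zeta$ for all $U = F(u)$. Then,
\[
\sum_{Y, Y'}N_{U}(Y, Y')\,d(Y)d(Y')\left\vert\frac{\zeta(Y)}{d(Y)} - \frac{\zeta(Y')}{d(Y')}\right\vert^{2} = 2d(U)\|\zeta\|^{2} - 2\,\mathrm{Re}\langle N_{U}\zeta, \zeta\rangle = 0.
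\]
Since $F$ is dominant, $\zeta$ is a multiple of $d$. But $\zeta$ is square-summable and $d\geqslant 1$.
\end{proof}

\section{Contraction along a wall}\label{sec:contraction}

In this section, $K$ is an arbitrary compact connected Lie group. For a dominant weight $\lambda$ and an element $b$ of a Yetter-Drinfeld algebra, we set
\[
s_{\lambda}(b) = b\lhd a_{\lambda}.
\]
Being compressions of $*$-homomorphisms, these maps are unital and completely positive. They satisfy $s_{\lambda}s_{\mu} = s_{\lambda+\mu}$ and commute with the action of $\T$. They will play the role of the positive Weyl chamber of a split torus.

\subsection{Highest weight coefficients}

Let $\omega$ be a dominant weight, let $u = u^{\omega}$ and let
\[
I(\omega) = \{\gamma\in\Pi\mid(\omega, \gamma) = 0\}.
\]
Every subset of $\Pi$ is of this form. We write $I = I(\omega)$ in this subsection.

\begin{lem}\label{lem:levi}
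\begin{enumerate}
\item We have $\pi_{I}(u_{i\xi}) = \pi_{I}(u_{\xi i}) = 0$ for $i\neq\xi$, and $\pi_{I}(a_{\omega})$ is a central unitary.
\item A state $\nu$ on $\pol$ such that $\nu(a_{\omega}^{*}a_{\omega}) = 1$ factors through $\pi_{I}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The line $\C\xi$ is invariant under $\LL_{I}$, which gives everything but centrality. The scalar in \eqref{eq:braiding} is constant on each irreducible $\LL_{I}$-submodule of $H_{v}$. Thus, the flip $\C\xi\otimes H_{v}\to H_{v}\otimes\C\xi$ is an intertwiner for $\LL_{I}$. This means that $\pi_{I}(a_{\omega})$ commutes with the coefficients of $v$.

(2) Let $(\tau, \mathcal{H}, \Omega)$ be the GNS construction of $\nu$. Since $\sum_{i}u_{i\xi}^{*}u_{i\xi} = 1$, we have $\tau(u_{i\xi})\Omega = 0$ for $i\neq\xi$. For any representation $v$ and any $\eta\in H_{v}$, Equation \eqref{eq:braiding} then gives
\[
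u_{13}v_{23}(\xi\otimes\eta\otimes\Omega) = c_{12}^{-1}v_{13}u_{23}c_{12}(\xi\otimes\eta\otimes\Omega)\in c^{-1}(H_{v}\otimes\xi)\otimes\mathcal{H} = \xi\otimes H_{v}\otimes\mathcal{H}.
\]
In other words $\tau(u_{i\xi}v_{kl})\Omega = 0$, so that $\tau(u_{i\xi}) = 0$ for $i\neq\xi$. The quotient of $C(\G)$ by the ideal generated by these coefficients defines a closed quantum subgroup, the stabilizer of $\C\xi$. It contains $\T$, hence is a Levi subgroup, which can only be $\LL_{I}$.
\end{proof}

By \eqref{eq:yd} and the first assertion, $s_{\omega}$ commutes with the action of $\LL_{I}$ on any Yetter-Drinfeld algebra. On $\pol$, we have $s_{\lambda}(f) = \sum_{j}(u^{\lambda}_{j\xi})^{*}fu^{\lambda}_{j\xi}$. The next lemma says that $s_{\omega}$ contracts $\G$ onto $\LL_{I}$. Related limits appear in the computation of Poisson boundaries in \cite{INT06, To07}.

\begin{lem}\label{lem:limit}
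For all $f\in\pol$, we have $h(s_{\omega}^{n}(f))\to h_{I}(f)$ as $n\to\infty$.
\end{lem}

\begin{proof}
For a basis vector $j$ of $u^{\lambda}$, set $\ell(j) = 2(\varrho, \lambda - \wt j)$, which is positive unless $j = \xi$. Let $\ell_{\lambda} = \sum_{j}p_{\lambda}(j)\ell(j)$. The probability $p_{\lambda}(j)$ is proportional to $q^{\ell(j)}$, and Weyl's formula reads
\[
\sum_{j}x^{\ell(j)} = \prod_{\kappa > 0}\frac{1 - x^{2(\lambda+\varrho, \kappa)}}{1 - x^{2(\varrho, \kappa)}},
\]
where $\kappa$ runs over the positive roots. Taking the logarithmic derivative at $x = q$ shows that the sequence $(\ell_{n\omega})_{n}$ converges.

Set $\nu_{n} = h\circ s_{\omega}^{n}$, $y_{ij} = u_{i\xi}u^{n\omega}_{j\xi}$ and $p(i, j) = h(y_{ij}^{*}y_{ij})$. Then,
\[
\sum_{j}p(i, j) = \nu_{n}(u_{i\xi}^{*}u_{i\xi}) \quad\text{and}\quad \sum_{i}p(i, j) = p_{n\omega}(j).
\]
Let $w$ be the isometric intertwiner from $u^{(n+1)\omega}$ to $u\boxtimes u^{n\omega}$ sending $\xi$ to $\xi\otimes\xi$. We have $y_{ij} = \sum_{k}w_{ij, k}u^{(n+1)\omega}_{k\xi}$, hence $p(i, j) = \sum_{k}\vert w_{ij, k}\vert^{2}p_{(n+1)\omega}(k)$ by \eqref{eq:orth}. Since $w$ preserves weights, it follows that $\sum_{i,j} p(i, j)(\ell(i) + \ell(j)) = \ell_{(n+1)\omega}$. Therefore,
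\[
\sum_{i}\ell(i)\,\nu_{n}(u_{i\xi}^{*}u_{i\xi}) = \ell_{(n+1)\omega} - \ell_{n\omega}\longrightarrow 0.
\]
By Lemma \ref{lem:levi}, any limit point of $(\nu_{n})$ factors through $\pi_{I}$. It is also invariant under $\LL_{I}$, because $h$ is and $s_{\omega}$ commutes with that action. It is therefore equal to $h_{I}$.
\end{proof}

\subsection{The representation of a parabolic state}\label{subsec:gns}

For the remainder of this section, we fix a braided commutative Yetter-Drinfeld algebra $A$, not necessarily ergodic, and a parabolic state $\psi$ on it. Let $\sigma$ be its GNS representation and let $B = \sigma(A)''$. We still denote by $\psi$ the vector state on $B$, and we let $H$ be the completion of $B$ for $\langle b, c\rangle = \psi(bc^{*})$.

\begin{lem}\label{lem:gns}
\begin{enumerate}
\item For $c\in\cA$, set $\theta(c) = c_{[0]}\lhd S(c_{[1]})$. Then $\psi(b\sigma(c)) = \psi(\sigma(\theta(c))b)$ for all $b\in B$. The state $\psi$ is faithful on $B$.
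\item The maps $\beta_{u}$ and the action of $\T$ induce normal $*$-homomorphisms on $B$. On $H$, we have $\langle b\lhd a, c\rangle = \langle b, c\lhd a^{*}\rangle$, so that $\pol$ acts by bounded operators.
\item If $b\in H$ satisfies $\|b\lhd a_{\omega}^{*}\| = \|b\|$, then $b\lhd f = 0$ for all $f\in\ker\pi_{I(\omega)}$.
\end{enumerate}
\end{lem}

\begin{proof}
In any module algebra, $b(c\lhd a) = ((b\lhd S(a_{(1)}))c)\lhd a_{(2)}$ and $(b\lhd a)c = (b(c\lhd S^{-1}(a_{(2)})))\lhd a_{(1)}$. By invariance of $\psi$, we get
\begin{equation}\label{eq:parts}
\psi(b(c\lhd a)) = \psi((b\lhd S(a))c) \quad\text{and}\quad \psi((b\lhd a)c) = \psi(b(c\lhd S^{-1}(a))).
\end{equation}

(1) The first equality and \eqref{eq:bc} give $\psi(bc) = \psi(\theta(c)b)$ on $\cA$, and this extends to $b\in B$ by normality. If $b\in B$ kills the cyclic vector, then $\psi(\sigma(c')b\sigma(c)) = \psi(\sigma(\theta(c)c')b) = 0$ for all $c, c'\in\cA$, hence $b = 0$.

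(2) The $*$-homomorphism $(\id\otimes\sigma)\beta_{u}$ pulls back the faithful normal state $\mathrm{tr}\otimes\psi$ to $\psi$, so that it induces a normal one on $B$. The same argument applies to $\T$. The formula for the adjoint follows from the second equality in \eqref{eq:parts}, since $c^{*}\lhd S^{-1}(a) = (c\lhd a^{*})^{*}$.

(3) We may assume that $\|b\| = 1$. Then $\nu(f) = \langle b\lhd f, b\rangle$ is a state satisfying $\nu(ff^{*}) = \|b\lhd f\|^{2}$, and Lemma \ref{lem:levi} applies.
\end{proof}

Our goal will be to reach, by contraction, the closed subspace
\[
H_{0} = \{b\in H\mid b\lhd f \text{ is fixed by } \T \text{ for all } f\in\pol\}.
\]
Let $\mu$ be a dominant weight with $I(\mu) = \emptyset$. For $b\in H_{0}$ and $i\neq\xi$, the vector $b\lhd(u^{\mu}_{i\xi})^{*}$ has a non-zero weight by \eqref{eq:weights}, hence vanishes. It follows that $\|b\lhd a_{\mu}^{*}\| = \|b\|$, so that $\pol$ acts on $H_{0}$ through $\pi_{\emptyset}$. In other words, there is a unitary representation $W$ of the character group of $\T$ on $H_{0}$ such that $b\lhd u_{jk} = \delta_{jk}W_{\wt j}b$.

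\begin{lem}\label{lem:ergodic}
If $A$ is ergodic, then $H_{0} = \C 1$.
\end{lem}

\begin{proof}
Let $Q$ be the orthogonal projection onto $H_{0}\ominus\C 1$, which commutes with $\lhd$. Let $y\in\cA$ and write $(Q\sigma\otimes\id)\alpha(y) = \sum_{k}b_{k}\otimes f_{k}$. Since $Q\sigma$ is $\T$-invariant, we may take $f_{k}\in\pol(\T\backslash\G)$, and then $f_{k}' = f_{k} - \cou(f_{k})$ lies in $\ker\pi_{\emptyset}$. By ergodicity, $(\id\otimes h)\alpha(s_{\mu}^{n}(y))$ is a scalar. Applying $Q\sigma$ and using \eqref{eq:yd}, we get with $u = u^{n\mu}$
\[
0 = \sum_{k, j}h(u_{j\xi}^{*}f_{k}u_{j\xi})\,W_{\wt j}b_{k} = \Big(\sum_{j}p_{n\mu}(j)W_{\wt j}\Big)Q\sigma(y) + \sum_{k, j}h(u_{j\xi}^{*}f_{k}'u_{j\xi})\,W_{\wt j}b_{k}.
\]
By the Cauchy-Schwarz inequality, $\sum_{j}\vert h(u_{j\xi}^{*}f_{k}'u_{j\xi})\vert\leqslant h(s_{\mu}^{n}(f_{k}'^{*}f_{k}'))^{1/2}$, which tends to $0$ by Lemma \ref{lem:limit}.

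The operator in parentheses is obtained by integrating the function $t\mapsto\ch_{n\mu}(tq^{-2\varrho})/\ch_{n\mu}(q^{-2\varrho})$ against the spectral measure of $W$ on $\T$. By Weyl's character formula, the modulus of this function converges uniformly to
\[
\prod_{\kappa > 0}\frac{1 - q^{2(\varrho, \kappa)}}{\vert 1 - q^{2(\varrho, \kappa)}t^{-\kappa}\vert},
\]
which is bounded away from $0$. Thus $Q\sigma(y) = 0$ for all $y\in\cA$, that is to say $Q = 0$.
\end{proof}

\subsection{The contraction procedure}\label{subsec:contraction}

We equip the algebraic tensor product $B\otimes\pol$ with the coaction $\id\otimes\Delta$, also denoted by $\alpha$, and with
\[
(b\otimes f)\lhd a = (b\lhd a_{(2)})\otimes S(a_{(1)})fa_{(3)}.
\]
This is a Yetter-Drinfeld structure, given by the same formula as the induced one in \cite[Sec 5]{FTW23}. The maps $s_{\lambda}$ extend to normal unital completely positive maps on $B\bar{\otimes}L^{\infty}(\G)$. By \eqref{eq:yd}, the map $\iota = (\sigma\otimes\id)\alpha : \cA\to B\otimes\pol$ is a Yetter-Drinfeld morphism.

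Let $\pol_{\lambda}$ be the span of the coefficients of $u^{\lambda}$, and let $\cA_{\lambda}$ be the corresponding spectral subspace. We denote by $\cM_{\lambda}$ the $\sigma$-weak closure of $\iota(\cA_{\lambda})$ in $B\otimes\pol_{\lambda}$. All the operations being separately $\sigma$-weakly continuous, $\cM = \bigoplus_{\lambda}\cM_{\lambda}$ is a Yetter-Drinfeld $*$-subalgebra of $B\otimes\pol$. The projections of $B\bar{\otimes}L^{\infty}(\G)$ onto the spaces $B\otimes\pol_{\lambda}$ are normal. Thus, the spectral components of a $\sigma$-weak limit of elements of $\cM$ belong to $\cM$.

We will use two maps on $\cM$. The first one is the $*$-homomorphism $e = \id\otimes\cou : \cM\to B$. It commutes with $\lhd$ and with $\T$, and satisfies
\begin{equation}\label{eq:e}
x = (e\otimes\id)\alpha(x).
\end{equation}
The second one is $\cE = \psi\otimes\id$. It commutes with $\lhd$ and with the coactions on the whole of $B\otimes\pol$, and it maps $\cM$ to $\pol(\T\backslash\G)$ because $\psi$ is $\T$-invariant.

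Let us call a von Neumann subalgebra $C\subset B$ \emph{stable} if it is preserved by $\lhd$ and by $\T$. In that case, $\cM(C) = \cM\cap(C\otimes\pol)$ is a Yetter-Drinfeld $*$-subalgebra. For each simple root $\gamma$, we fix a dominant weight $\omega$ with $I(\omega) = \{\gamma\}$ and we set $Z_{\gamma} = \ker\gamma\subset\T$. This group acts by scalars in each irreducible representation of $\LL_{\gamma}$. We define
\[
B_{\gamma} = \{b\in B\mid s_{\omega}(b) = b \text{ and } z\cdot b = b \text{ for all } z\in Z_{\gamma}\}.
\]

\begin{lem}
The space $B_{\gamma}$ is a stable von Neumann subalgebra.
\end{lem}

\begin{proof}
The fixed points of $s_{\omega}$ form a von Neumann algebra because $s_{\omega}$ preserves a faithful normal state, and $B_{\gamma}$ is clearly preserved by $\T$. Let $b\in B_{\gamma}$. As $s_{\omega}$ is a contraction on $H$, its adjoint also fixes $b$. By Lemma \ref{lem:gns}, $b\lhd f$ then only depends on $\pi_{\gamma}(f)$. Since $\pi_{\gamma}(a_{\omega})$ is central, $b\lhd f$ is fixed by $s_{\omega}$. It is also fixed by $Z_{\gamma}$, because of \eqref{eq:weights} and the fact that $\pi_{\gamma}(u_{ij}) = 0$ unless $\wt j - \wt i\in\Z\gamma$.
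\end{proof}

We can now state the main step.

\begin{propo}\label{prop:contraction}
Let $C\subset B$ be stable and let $\gamma\in\Pi$. If $\psi\otimes\cou$ and $\psi\otimes h_{\gamma}$ differ on $\cM(C)$, then $\cE(\cM(C\cap B_{\gamma}))\neq\C$.
\end{propo}

\begin{proof}
Write $s = s_{\omega}$ and choose $x\in\cM(C)$ on which the two functionals differ. Both are $\T$-invariant on $\cM$, so that we may assume after averaging that $x$ is fixed by $Z_{\gamma}$. For $y\in B\otimes\pol$, let $\Theta(y)\in B\bar{\otimes}L^{\infty}(\G)$ be the $\sigma$-weak limit of $N^{-1}\sum_{n < N}s^{n}(y)$ along a fixed free ultrafilter. Then $\Theta\circ s = \Theta$, and the spectral components of $\Theta(x)$ belong to $\cM$. It is enough to prove that $\Theta(x)\in(C\cap B_{\gamma})\bar{\otimes}L^{\infty}(\G)$ and that $(\psi\otimes\id)\Theta(x)$ is not a scalar.

By the Kadison-Schwarz inequality,
\[
(\psi\otimes h)\big(s^{n}(y)^{*}s^{n}(y)\big)\leqslant(\psi\otimes h)\big(s^{n}(y^{*}y)\big) = h\big(s^{n}(\cE(y^{*}y))\big).
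\]
Lemma \ref{lem:limit} therefore yields
\begin{equation}\label{eq:key}
(\psi\otimes h)\big(\Theta(y)^{*}\Theta(y)\big)\leqslant(\psi\otimes h_{\gamma})(y^{*}y).
\end{equation}
In particular, $\Theta(y)$ only depends on $(\id\otimes\pi_{\gamma})(y)$. Now, by Lemma \ref{lem:levi},
\[
(\id\otimes\pi_{\gamma})(s(b\otimes f)) = \sum_{j, k}(b\lhd u^{\omega}_{jk})\otimes\pi_{\gamma}\big((u^{\omega}_{j\xi})^{*}fu^{\omega}_{k\xi}\big) = s(b)\otimes\pi_{\gamma}(f),
\]
so that $\Theta(b\otimes f) = \Theta(s(b)\otimes f)$. By the mean ergodic theorem, the Ces\`aro means of $s^{n}(b)$ converge strongly to an element $P(b)\in B$ fixed by $s$. Using \eqref{eq:key} again, we conclude that $\Theta = \Theta\circ(P\otimes\id)$.

By \eqref{eq:e} and the equivariance of $e$, letting $z\in Z_{\gamma}$ act on the first leg of $x$ amounts to translating its second leg by $z$ on the left. After applying $\pi_{\gamma}$, this is the same as translating on the right, which fixes $x$. Thus, the first leg of $(\id\otimes\pi_{\gamma})(x)$ consists of elements of $C$ fixed by $Z_{\gamma}$, and $P$ maps those into $C\cap B_{\gamma}$. It follows that $\Theta(x) = \Theta(x')$ for some $x'\in(C\cap B_{\gamma})\otimes\pol$. That space is preserved by $s$, which proves the first claim.

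For the second one, set $f = \cE(x)$, so that $\cou(f)\neq h_{\gamma}(f)$. The element $g = (\psi\otimes\id)\Theta(x)$ is a $\sigma$-weak limit of the Ces\`aro means of $s^{n}(f)$. Let $\mu$ be dominant with $I(\mu) = \emptyset$. Since $s_{\mu}$ is normal and commutes with $s$, Lemma \ref{lem:limit} gives
\[
h(s_{\mu}^{m}(g)) = h_{\gamma}(s_{\mu}^{m}(f)) \quad\text{for all } m\geqslant 0.
\]
For $m = 0$, this is $h_{\gamma}(f)$. On the other hand, $\pi_{\gamma}(a_{\mu})$ is the highest weight coefficient of weight $\mu$ for $\LL_{\gamma}$. Lemma \ref{lem:limit} applied to $\LL_{\gamma}$ shows that as $m\to\infty$, the right-hand side tends to $h_{\emptyset}(f)$, which equals $\cou(f)$ because $f\in\pol(\T\backslash\G)$. The sequence is not constant, hence $g$ is not a scalar.
\end{proof}

The higher rank assumption enters in the next statement. A simple root is \emph{isolated} if it is orthogonal to all the other ones.

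\begin{propo}\label{prop:twice}
Assume that $\psi$ is not $\LL_{\gamma}$-invariant for some simple root $\gamma$ which is not isolated. Then, there is a Yetter-Drinfeld $*$-subalgebra $\cN\subset\cM$ such that $e(\cN)\subset H_{0}$ and $\cE(\cN)\neq\C$.
\end{propo}

\begin{proof}
Since $e(\cN)$ is preserved by $\lhd$, it is enough to ensure that $\T$ acts trivially on it. By assumption, $\psi\otimes\cou\neq\psi\otimes h_{\gamma}$ on $\iota(\cA)$, so that $\cE(\cM(B_{\gamma}))\neq\C$ by Proposition \ref{prop:contraction}. Let $\gamma'\neq\gamma$ be a simple root with $(\gamma, \gamma')\neq 0$. There are two cases.

If $\psi\otimes\cou$ and $\psi\otimes h_{\gamma'}$ differ on $\cM(B_{\gamma})$, we contract again and take $\cN = \cM(B_{\gamma}\cap B_{\gamma'})$. A character of $\T$ which is trivial on $Z_{\gamma}$ and on $Z_{\gamma'}$ belongs to $\Z\gamma\cap\Z\gamma' = \{0\}$. Thus $\T$ acts trivially on $B_{\gamma}\cap B_{\gamma'}$.

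Otherwise, we take $\cN = \cM(B_{\gamma})$. If $x\in\cN$ and $e(x) = 0$, then
\[
(\psi\otimes h_{\gamma'})(x^{*}x) = \psi(e(x)^{*}e(x)) = 0.
\]
By faithfulness and \eqref{eq:e}, this gives $(e\otimes\pi_{\gamma'})\alpha(x) = 0$. The kernel of $e$ on $\cN$ is therefore invariant under $\LL_{\gamma'}$, and the action of $\T$ on $e(\cN)$ extends to $\LL_{\gamma'}$. In particular, its set of weights is stable under the reflection associated with $\gamma'$. These weights belong to $\Z\gamma$, and the reflection sends no non-zero multiple of $\gamma$ to a multiple of $\gamma$. Hence they are all zero.
\end{proof}

\section{The structure theorem}\label{sec:structure}

We say that a functor $F$ on $\rep(\G)$ \emph{factors through} $\LL_{I}$ if it is unitarily monoidally isomorphic to $F_{0}\circ\Res$, where $F_{0}$ is a unitary tensor functor on $\rep(\LL_{I})$. In terms of actions, this means that the Yetter-Drinfeld algebra of $F$ is induced from that of $F_{0}$, see \cite[Sec 5]{FTW23}. Here is our main result.

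\begin{theo}\label{thm:main}
Let $K$ be a compact connected simple Lie group of rank at least two and let $0 < q < 1$. Let $F : \rep(K_{q})\to\cD$ be a dominant unitary tensor functor to a C*-tensor category with simple unit. Then, exactly one of the following holds:
\begin{enumerate}
\item $F$ is an equivalence;
\item $F$ factors through $\LL_{I}$ for some $I\neq\Pi$;
\item $F$ preserves intrinsic dimensions and $\cD$ is a fusion category.
\end{enumerate}
\end{theo}

An arbitrary functor becomes dominant once its target is replaced by the subcategory that it generates, so this is no restriction. By Theorem \ref{thm:duality}, we may assume that $F = F_{A}$ for an ergodic algebra $A$. The proof splits into two parts, according to whether a parabolic state on $A$ is $\G$-invariant or not. Note that a state which is $\LL_{\gamma}$-invariant for all $\gamma\in\Pi$ is $\G$-invariant, since it is then invariant under generators of the quantized enveloping algebra.

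\subsection{Induced actions}

The first part holds for any compact connected Lie group $K$.

\begin{propo}\label{prop:induced}
Let $A$ be an ergodic braided commutative Yetter-Drinfeld algebra with a parabolic state $\psi$. If $\psi$ is not $\LL_{\gamma}$-invariant for some simple root $\gamma$ which is not isolated, then $F_{A}$ factors through $\LL_{I}$ for some $I\neq\Pi$.
\end{propo}

\begin{proof}
The spectral subspaces of $A$ are finite-dimensional, so that $\cM = \iota(\cA)$. Moreover, $\iota$ is injective because $(\psi\otimes h)\circ\iota$ is the invariant state. Let $\cN$ be given by Proposition \ref{prop:twice}. By Lemma \ref{lem:ergodic}, $e(\cN) = \C 1$, hence $\cN = 1\otimes\cE(\cN)$ by \eqref{eq:e}. Thus $\cN$ is isomorphic to a non-trivial Yetter-Drinfeld $*$-subalgebra of $\pol(\T\backslash\G)$, that is to say to $\pol(\LL_{I}\backslash\G)$ for some $I\neq\Pi$. We obtain a Yetter-Drinfeld morphism $C(\LL_{I}\backslash\G)\to A$, and Theorem \ref{thm:duality} turns it into a factorization of $F_{A}$.
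\end{proof}

\subsection{Actions with an invariant state}

In this subsection, $K$ is simple of rank at least two. We will apply the contraction procedure to a larger, non-ergodic algebra. The next lemma reflects the fact that a proper parabolic subgroup contains no non-central normal subgroup.

\begin{lem}\label{lem:normal}
Let $A$ be a Yetter-Drinfeld algebra on which $\lhd$ factors through $\pi_{I}$ for some $I\neq\Pi$. Then, the action of $\G$ on $A$ is trivial.
\end{lem}

\begin{proof}
Let $\omega$ be dominant with $I(\omega) = I$, let $u = u^{\omega}$ and let $p$ be the projection onto $\C\xi$. By Lemma \ref{lem:levi}, the range of $\beta_{u}$ commutes with $p$ and $s_{\omega}$ is invertible. Let $b\in\cA$ and set $X = (\beta_{u}\otimes\id)\alpha(b)$. Condition \eqref{eq:yd} reads $(\id\otimes\alpha)\beta_{u}(b) = u_{13}^{*}Xu_{13}$. Thus $X$ commutes with $p$ and with $u_{13}pu_{13}^{*}$, hence with
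\[
pu_{13}pu_{13}^{*}p = p\otimes 1\otimes a_{\omega}a_{\omega}^{*}.
\]
This means that $s_{\omega}(b_{[0]})\otimes[b_{[1]}, a_{\omega}a_{\omega}^{*}] = 0$. Consequently, $a_{\omega}a_{\omega}^{*}$ commutes with the coefficients of every irreducible representation $v$ occurring in $A$.

Assume that such a $v$ is non-trivial. Let $\gamma\notin I$ and consider the morphism $\pol\to\pol(SU_{r}(2))$ associated with $\gamma$, where $r = q^{(\gamma, \gamma)/2}$. Let $x$ be the highest weight coefficient of the two-dimensional representation and let $y = 1 - xx^{*}$, so that $xy = r^{\pm 2}yx$. The image of $a_{\omega}a_{\omega}^{*}$ is $x^{k}x^{*k}$ for some $k\geqslant 1$, which is a polynomial of degree $k$ in $y$. Since $K$ is simple, $v$ is non-trivial on $SU_{r}(2)$, hence one of its coefficients is mapped to $x^{m}$ for some $m\geqslant 1$. But $\pol(SU_{r}(2))$ is a domain, so that $x^{m}$ commutes with no non-constant polynomial in $y$. This is a contradiction.
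\end{proof}

\begin{propo}\label{prop:extension}
Let $A_{0}\subset A$ be braided commutative Yetter-Drinfeld algebras, with $A_{0}\neq\C$ ergodic. If $\psi$ is a parabolic state on $A$ whose restriction to $A_{0}$ is $\G$-invariant, then $\psi$ is $\G$-invariant.
\end{propo}

\begin{proof}
Assume that it is not. No simple root being isolated, Proposition \ref{prop:twice} provides a subalgebra $\cN\subset\cM$. Let $\cA_{0}$ be the core of $A_{0}$. The restriction of $\psi$ to it is faithful, so that we can see $\cA_{0}$ as a subalgebra of $B$.

The orthogonal projection of $H$ onto the closure of $\cA_{0}$ commutes with $\T$ and with $\lhd$. By Lemma \ref{lem:ergodic} applied to $A_{0}$, it maps $H_{0}$ to $\C 1$. Since $e(\cN)\subset H_{0}$ is self-adjoint, it follows that
\begin{equation}\label{eq:indep}
\psi(bc) = \psi(b)\psi(c) = \psi(cb) \quad\text{for all } b\in e(\cN) \text{ and } c\in\cA_{0}.
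\end{equation}

Let $x = \sum_{k}b_{k}\otimes f_{k}\in\cM$ and $y\in\cA_{0}$. We claim that
\begin{equation}\label{eq:commutation}
y\,e(x) = \sum_{k}b_{k}(y\lhd f_{k}).
\end{equation}
Indeed, this is \eqref{eq:bc} when $x\in\iota(\cA)$, and both sides are $\sigma$-weakly continuous in $x$ on each $B\otimes\pol_{\lambda}$.

Now take $x\in\cN$, so that we may assume $b_{k}\in e(\cN)$ by \eqref{eq:e}, and set $g = \cE(x)$. We multiply \eqref{eq:commutation} on the right by $c\in\cA_{0}$ and apply $\psi$. By \eqref{eq:indep}, the right-hand side gives $\psi((y\lhd g)c)$. By Lemma \ref{lem:gns} and \eqref{eq:indep}, the left-hand side gives
\[
\psi(\theta(c)y\,e(x)) = \psi(\theta(c)y)\,\psi(e(x)) = \cou(g)\psi(yc).
\]
Therefore, $y\lhd g = \cou(g)y$ for all $y\in\cA_{0}$ and all $g\in\cE(\cN)$.

The same then holds for all $g$ in the algebra generated by $\cE(\cN)$. This is a non-trivial Yetter-Drinfeld $*$-subalgebra of $\pol(\T\backslash\G)$, hence it equals $\pol(\LL_{I}\backslash\G)$ for some $I\neq\Pi$. If $I(\omega) = I$, then it contains $a_{\omega}^{*}a_{\omega}$ by Lemma \ref{lem:levi}, so that $\|y\lhd a_{\omega}^{*}\| = \|y\|$ in $H$ for all $y\in\cA_{0}$. By Lemma \ref{lem:gns}, $\lhd$ factors through $\pi_{I}$ on $\cA_{0}$. By Lemma \ref{lem:normal}, $\G$ then acts trivially on $A_{0}$, which is impossible since $A_{0}\neq\C$ is ergodic.
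\end{proof}

\begin{propo}\label{prop:finite}
Let $A$ be an ergodic braided commutative Yetter-Drinfeld algebra whose $\G$-invariant state is $\widehat{\G}$-invariant. Then $F_{A}$ preserves intrinsic dimensions, and either $A = \C$ or $\cC_{A}$ is a fusion category.
\end{propo}

\begin{proof}
The first assertion is part of Lemma \ref{lem:states}. Assume that $A\neq\C$ and write $\cD = \cC_{A}$ and $F = F_{A}$. We use the C*-tensor category $\widehat{\cD}$ of \cite[Sec 2]{NY17}. A morphism from $U$ to $V$ in $\widehat{\cD}$ is a bounded family $X = (X_{Y} : Y\otimes U\to Y\otimes V)_{Y\in\cD}$ which is natural in $Y$, and
\[
(X\otimes 1_{U'})_{Y} = X_{Y}\otimes 1_{U'}, \qquad (1_{U'}\otimes X)_{Y} = X_{Y\otimes U'}.
\]
The endomorphism algebra of its unit is $\ell^{\infty}(\irr(\cD))$, and $\cD$ is a tensor subcategory of $\widehat{\cD}$. By Theorem \ref{thm:duality}, the composition of $F$ with this inclusion corresponds to a braided commutative Yetter-Drinfeld algebra containing $A$. Extend the invariant state of $A$ to a parabolic state on it. By Proposition \ref{prop:extension}, the extension is $\G$-invariant. Let $m$ be its restriction to $\ell^{\infty}(\irr(\cD))$.

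Let $U = F(u)$ and let $g$ be a bounded function on $\irr(\cD)^{2}$. Consider the endomorphism $X$ of $U$ in $\widehat{\cD}$ such that $X_{Y}$ is the scalar $g(Y, Y')$ on the $Y'$-isotypic component of $Y\otimes U$. Since $F$ sends standard solutions to standard solutions, the equality of Lemma \ref{lem:states} for $X$ reads
\[
m\Big(Y\mapsto\sum_{Y'}g(Y, Y')N_{U}(Y, Y')\frac{d(Y')}{d(Y)}\Big) = m\Big(Y'\mapsto\sum_{Y}g(Y, Y')N_{U}(Y, Y')\frac{d(Y)}{d(Y')}\Big).
\]
We conclude with Day's convexity argument. Write $m$ as a weak-$*$ limit of probability measures $m_{i}$ on $\irr(\cD)$ and set
\[
k_{i}(Y, Y') = m_{i}(Y)N_{U}(Y, Y')\frac{d(Y')}{d(Y)}, \qquad k_{i}'(Y, Y') = m_{i}(Y')N_{U}(Y, Y')\frac{d(Y)}{d(Y')}.
\]
Both kernels have total mass $d(U)$, and $k_{i} - k_{i}'$ tends to $0$ weakly in $\ell^{1}$. Passing to convex combinations, we can assume that it tends to $0$ in norm for every $u$. The unit vectors $\zeta_{i} = \sqrt{m_{i}}$ then satisfy
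\[
d(U)\geqslant\langle N_{U}\zeta_{i}, \zeta_{i}\rangle = \sum_{Y,Y'}\sqrt{k_{i}k_{i}'}\geqslant\sum_{Y,Y'}\min(k_{i}, k_{i}')\longrightarrow d(U),
\]
and Proposition \ref{prop:T} shows that $\irr(\cD)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\psi$ be a parabolic state on $A$. If it is $\G$-invariant, then (1) or (3) holds by Proposition \ref{prop:finite}. Otherwise, (2) holds by Proposition \ref{prop:induced}.

Clearly, (1) and (3) exclude each other, and in both cases $F$ preserves dimensions. It remains to see that it does not in case (2). For $I\neq\Pi$, the restriction to $\LL_{I}$ strictly decreases the dimension of the adjoint representation, because $\varrho$ differs from the half-sum of the positive roots of $\LL_{I}$. Since a unitary tensor functor never increases dimensions, the proof is complete.
\end{proof}

\subsection{Iterating the theorem}

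In case (2), one can start again with the Levi subgroup. If $J$ is a connected component of $I$ in the Dynkin diagram, let $\G_{J}$ be the deformation of the adjoint group with simple roots $J$. It is a quotient of $\LL_{I}$, so that $\rep(\G_{J})$ is a full subcategory of $\rep(\LL_{I})$.

\begin{theo}\label{thm:general}
Let $K$ be any compact connected Lie group and let $F$ be a unitary tensor functor from $\rep(K_{q})$ to a C*-tensor category with simple unit. Then, $F\cong F_{0}\circ\Res$ for some $I\subset\Pi$ and some unitary tensor functor $F_{0}$ on $\rep(\LL_{I})$ with the following property. For each connected component $J$ of $I$ with at least two elements, the restriction of $F_{0}$ to $\rep(\G_{J})$ preserves intrinsic dimensions, and either is fully faithful or generates a fusion category.
\end{theo}

\begin{proof}
Take $I$ minimal such that $F$ factors through $\LL_{I}$. Let $A$ be the Yetter-Drinfeld algebra over $\LL_{I}$ corresponding to $F_{0}$, and let $\psi$ be a parabolic state on it. By minimality and Proposition \ref{prop:induced} applied to $\LL_{I}$, the state $\psi$ is $\LL_{\gamma}$-invariant for all $\gamma\in J$. The algebra corresponding to the restriction of $F_{0}$ is spanned by the spectral subspaces of $A$ associated with $\rep(\G_{J})$. On it, $\psi$ is invariant under $\G_{J}$ and under its dual, so that Proposition \ref{prop:finite} applies.
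\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Generic parameters and fiber functors}

The quantum dimension of the adjoint representation of a simple factor is a symmetric Laurent polynomial in $q$, with integer coefficients and leading coefficient $1$. If it is an algebraic integer, then so are $q$ and $q^{-1}$, that is to say $q$ is an \emph{algebraic unit}. This excludes for instance all rational and all transcendental values of $q$. Since dimensions in a unitary fusion category are algebraic integers, Theorem \ref{thm:main} gives a converse to the induction procedure of \cite{FTW23}.

\begin{coro}
Let $K$ be simple of rank at least two and assume that $q$ is not an algebraic unit. Then, every non-trivial ergodic braided commutative Yetter-Drinfeld algebra over $K_{q}$ is induced from a proper Levi subgroup.
\end{coro}

Recall from \cite{BDV06} that unitary fiber functors on $\rep(\G)$ describe both the compact quantum groups which are monoidally equivalent to $\G$ and the ergodic actions of full quantum multiplicity. Composing a unitary fiber functor on $\rep(\LL_{I})$ with the restriction yields one on $\rep(\G)$. For most values of $q$, it is enough to use Levi subgroups of a very special kind.

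\begin{coro}\label{cor:fiber}
Let $K$ be a compact connected Lie group and assume that $q$ is not an algebraic unit. Then, every unitary fiber functor on $\rep(K_{q})$ factors through $\LL_{I}$ for a set $I$ of pairwise orthogonal simple roots.
\end{coro}

\begin{proof}
We apply Theorem \ref{thm:general}. If $I$ had a component $J$ with at least two elements, then the quantum dimension of the adjoint representation of $\G_{J}$ would be the dimension of a Hilbert space, hence an integer.
\end{proof}

\begin{exe}
Consider $SU_{q}(3)$, with roots of square length $2$, and assume only that $q^{2} + q^{-2}$ is not an integer. The quantum dimension of the fundamental representation is then not an integer. By Theorem \ref{thm:main}, the unitary fiber functors on $\rep(SU_{q}(3))$ are exactly the compositions of the restriction to one of the two Levi subgroups $U_{q}(2)$ with a unitary fiber functor on $\rep(U_{q}(2))$. The quantum groups arising from the latter were determined by C. Mrozinski in \cite{Mr14}. No assumption is made here on the dimension of the fiber functor.
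\end{exe}

\subsection{A normal subgroup theorem}

Closed quantum subgroups of a compact quantum group are the quotients of its discrete dual. The first assertion below is therefore the analogue of Margulis' theorem on the quotients of a higher rank lattice.

\begin{coro}\label{cor:nst}
Let $K$ be simple of rank at least two and let $\HH$ be a compact quantum group which is monoidally equivalent to $K_{q}$.
\begin{enumerate}
\item If $\HH$ is of Kac type, then every proper closed quantum subgroup of $\HH$ is finite.
\item Otherwise, $\HH$ has a closed quantum subgroup which is monoidally equivalent to a proper Levi subgroup of $K_{q}$.
\end{enumerate}
\end{coro}

\begin{proof}
(1) A proper closed quantum subgroup $\HH'$ is again of Kac type. The restriction functor $\rep(K_{q})\simeq\rep(\HH)\to\rep(\HH')$ is therefore dominant, preserves dimensions and is not an equivalence. By Theorem \ref{thm:main}, $\rep(\HH')$ is a fusion category.

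(2) The canonical fiber functor of $\HH$ does not preserve dimensions, hence it factors through a proper Levi subgroup $\LL_{I}$. By Tannaka-Krein duality, the resulting fiber functor on $\rep(\LL_{I})$ defines a compact quantum group. It is a closed quantum subgroup of $\HH$ because the restriction to $\LL_{I}$ is dominant.
\end{proof}

\begin{exe}
It is a known consequence of the work of F. Jaeger \cite{Ja92} and G. Kuperberg \cite{Ku97}, together with \cite{Ba05}, that the quantum automorphism group of the Higman-Sims graph is monoidally equivalent to $SO_{q}(5)$. Here $q$ is the inverse of the golden ratio and short roots have square length $2$. By Corollary \ref{cor:nst}, this is an infinite quantum subgroup of $S_{100}^{+}$ all of whose proper closed quantum subgroups are finite. Restricting to the classical automorphism group of the graph shows that case (3) of Theorem \ref{thm:main} does occur.
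\end{exe}

\begin{rem}
Neither the assumption on the rank nor the assumption $q\neq 1$ can be dropped. For $N\geqslant 5$, the quantum permutation group $S_{N}^{+}$ is of Kac type and monoidally equivalent to some $SO_{q}(3)$, but it contains the infinite quantum subgroup $S_{N-1}^{+}$. For $q = 1$, the restriction to $SO(3)\subset SU(3)$ satisfies none of the three conclusions. Let us also stress that we do not classify the functors of case (3). In particular, we do not know whether there is one for $SU_{q}(n)$ with $n\geqslant 3$.
\end{rem}

\appendix

\section{Quantum subgroups containing the maximal torus}\label{app:levi}

The following fact is known to specialists. We recall how it follows from the classification of the irreducible representations of $C(\G)$ due to Y. Soibelman, see \cite{KS98}. Each simple root $\gamma$ gives a representation $\tau_{\gamma}$ of $C(\G)$, coming from the corresponding copy of quantum $SU(2)$, which weakly contains the counit. Every irreducible representation of $C(\G)$ is equivalent to a tensor product $\tau_{\gamma_{1}}\otimes\cdots\otimes\tau_{\gamma_{k}}\otimes t$, where $t\in\T$ and $\gamma_{1}\cdots\gamma_{k}$ is a reduced word. Those which factor through $C(\LL_{I})$ are the ones whose letters all belong to $I$.

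\begin{lem}
Every closed quantum subgroup $\HH$ of $\G$ containing $\T$ is a Levi subgroup.
\end{lem}

\begin{proof}
Let $I$ be the set of simple roots $\gamma$ such that $\tau_{\gamma}$ factors through $C(\HH)$. The representations which factor through $C(\HH)$ are stable under tensor products and weak containment, and include the characters $t\in\T$. They therefore include all the irreducible representations of $C(\LL_{I})$. Conversely, assume that $\tau_{\gamma_{1}}\otimes\cdots\otimes\tau_{\gamma_{k}}\otimes t$ factors through $C(\HH)$. Tensoring with $t^{-1}$ gives a representation which weakly contains each $\tau_{\gamma_{i}}$, so that $\gamma_{i}\in I$ for all $i$. The two quotients $C(\HH)$ and $C(\LL_{I})$ of $C(\G)$ have the same irreducible representations, hence are equal.
\end{proof}

\end{document}
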